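\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The kinetic equation for gravity-capillary waves]{Validity and breakdown of the wave kinetic equation for one-dimensional gravity-capillary waves}
\author{Claude}
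\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the full gravity-capillary water-wave system with a one-dimensional interface, for Gaussian data of amplitude $\eps$ on a large torus. We prove that solutions stay smooth up to time $\eps^{-2+\delta}$ for every $\delta>0$, which is the kinetic time up to an arbitrarily small power, and we compute their spectrum.

In the variable $\tau=\eps^2t$, the spectrum agrees with the solution of the three-wave kinetic equation at orders $\tau$ and $\tau^2$. At order $\tau^3$ it does not. The discrepancy is explicit and independent of $\eps$, and it comes from a hexagonal recollision of three wave packets. In particular, the kinetic equation cannot hold on the kinetic time scale with any power rate of convergence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A wave kinetic equation makes a prediction about a Hamiltonian system: for small random data in a large box, the energy spectrum should evolve slowly according to a closed collision equation. Deng, Ionescu and Pusateri \cite{DIP3} recently computed this equation for gravity-capillary waves with a one-dimensional interface and developed its Cauchy theory. Their computation is formal, and they left open whether the equation describes water waves.

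In this paper we test the prediction against the full water-wave system. We show that it is correct to second order in the kinetic time variable, and we show that it is wrong at third order.

The fluid is incompressible, irrotational and infinitely deep. Gravity and surface tension are normalized to $1$, and $x\in\T_R:=\R/(2\pi R\Z)$. The elevation $h$ and the surface potential $\phi$ solve Zakharov's system \cite{Zak,Lannes}
\begin{equation}\label{WW}
\partial_th=G(h)\phi,\qquad
\partial_t\phi=-h+\partial_x\Big[\frac{h_x}{\sqrt{1+h_x^2}}\Big]-\frac{\phi_x^2}{2}+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)},
\end{equation}
where $G(h)$ is the rescaled Dirichlet--Neumann operator. We assume $\int h=0$ and take $\phi$ modulo constants. With $D=-i\partial_x$, set
\[
u:=\langle D\rangle h+i|D|^{1/2}\phi,\qquad \Lambda(\xi):=\sqrt{|\xi|+|\xi|^3},\qquad
\widehat u(\xi):=\int_{\T_R}ue^{-ix\xi}\,dx,\quad \xi\in\Z_R:=R^{-1}\Z .
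\]
As in \cite{DIP3}, the data and the normalized spectrum are
\begin{equation}\label{data}
\widehat u(0,\xi)=\eps R^{1/2}\sqrt{\varphi(\xi)}\,g_\xi,\qquad
\mathsf S(t,\xi):=\frac{|\widehat u(t,\xi)|^2}{\eps^2R},
\end{equation}
where the $g_\xi$ are independent standard complex Gaussians. The data have amplitude about $\eps$ and energy about $\eps^2R$, which need not be small.

\subsection{The kinetic equation}\label{sec:WKE}
A \emph{triad} is a triple $k=(k_1,k_2,k_3)$ such that
\[
0<k_1\le k_2,\qquad k_3=k_1+k_2,\qquad \omega_3=\omega_1+\omega_2,\qquad\text{where }\omega_j:=\Lambda(k_j).
\]
Let $c_j:=\Lambda'(k_j)$ be the group velocities. We use the following facts from \cite[Section 2.1]{DIP3}. The triads form a smooth curve $k_1=p_-(k_2)$, $k_3=p_+(k_2)$, $k_2\ge1/\sqrt2$. For $k_2>1/\sqrt2$ we have $p_-'<0<p_+'$ and $c_1<c_2<c_3$. For $q\in I:=(1/\sqrt2,\sqrt2)$, put
\[
x_0=q,\qquad x_{\ell+1}=p_+(x_\ell),\qquad y_\ell=p_-(x_\ell).
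\]
The maps $x_\ell,y_\ell$ are diffeomorphisms of $I$ onto pairwise disjoint intervals. These intervals and their reflections make up the open set $A_0$ of \cite{DIP3}. Its complement is countable, and consists of $0$ and the frequencies linked to the degenerate triad $k_1=k_2$. Every triad in $A_0$ is of the form $(y_\ell,x_\ell,x_{\ell+1})(q)$, and we call $\ell$ its \emph{level}.

Given a triad and a spectrum $\psi$, let $(s_1,s_2,s_3):=(1,1,-1)$ and
\[
\begin{gathered}
d_1:=c_3-c_2,\qquad d_2:=c_3-c_1,\qquad d_3:=c_2-c_1,\qquad
\Gamma:=\frac{k_1k_2k_3\,\omega_1\omega_2}{8\pi\omega_3},\\
b_j:=\psi(k_j)/\omega_j,\qquad \mathsf F:=b_1b_3+b_2b_3-b_1b_2 .
\end{gathered}
\]
After the Dirac masses are integrated out (see \cite[Section 3.1]{DIP3}), the kinetic equation reads
\begin{equation}\label{WKE}
\partial_\tau\psi=\mathcal Q[\psi],\qquad \psi(0)=\varphi,\qquad
\mathcal Q[\psi](\xi):=\sum_{(k,j):\,k_j=\xi}s_j\omega_j\frac{\Gamma\,\mathsf F}{d_j}.
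\end{equation}
The sum has at most two terms. If $\varphi\in C_c^\infty(A_0)$, then \eqref{WKE} reduces to finitely many ordinary differential equations for each $q$. Hence, for small $\tau$, the solution $\psi$ is smooth and has fixed compact support. We define the \emph{defect}
\begin{equation}\label{defect}
\mathcal D[\psi](\xi):=\frac13\sum_{(k,j):\,k_j=\xi}s_j\omega_j\frac{\Gamma\,\mathsf F}{d_j}\cdot\frac{\Gamma^2}{d_2^2}\,(b_1+b_2)(b_2-b_3).
\end{equation}
For $\xi<0$, both $\mathcal Q$ and $\mathcal D$ are defined by reflection.

\subsection{Main results}

\begin{theorem}\label{thm1}
There is an absolute constant $\nu_0>0$ with the following property. Let $0\le\varphi\in C_c^\infty(A_0)$, $\delta\in(0,1)$ and $A\ge2$. Assume that $\eps$ is sufficiently small and $\eps^{-2}\le R\le\eps^{-A}$, and set $T:=\eps^{-2+\delta}$.

(i) (Long-time regularity) On an event $\mathcal G$ of probability at least $1-\eps^A$, the problem \eqref{WW}--\eqref{data} has a smooth solution on $[0,T]$, and $\|u(t)\|_{W^{9,\infty}}\le\eps^{1-\delta/4}$.

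(ii) (The mean spectrum) Let $\psi$ solve \eqref{WKE}. For $t\in[0,T]$ and $\tau=\eps^2t$,
\begin{equation}\label{main}
\frac1R\sum_{\xi\in\Z_R}\Big|\E\big[\mathbf 1_{\mathcal G}\,\mathsf S(t,\xi)\big]-\psi(\tau,\xi)-\tau^3\mathcal D[\varphi](\xi)\Big|\lesssim\eps^{7\delta/2}+\eps^{\nu_0}.
\end{equation}

(iii) (Individual solutions) For each $t\in[0,T]$ and each function $\beta$ with $|\beta|\le1$, with probability at least $1-2\eps^A$,
\[
\Big|\frac1R\sum_{\xi\in\Z_R}\beta(\xi)\big(\mathsf S(t,\xi)-\psi(\tau,\xi)-\tau^3\mathcal D[\varphi](\xi)\big)\Big|\lesssim\eps^{7\delta/2}+\eps^{\nu_0}.
\]
\end{theorem}

At $t=T$ we have $\tau=\eps^\delta$, so for small $\delta$ the error is $o(\tau^3)$. Theorem \ref{thm1} therefore justifies the terms of order $\tau$ and $\tau^2$ in the solution of \eqref{WKE}. It also shows that the next term is incorrect.

\begin{theorem}[Breakdown]\label{thm2}
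Let $\varphi$, $A$, $R$ be as above, and assume that for the spectrum $\varphi$ some triad satisfies $\mathsf F\neq0$ and $b_2\ne b_3$. Then there are $\beta\in C_c^\infty(\R)$ and $c_*>0$ such that, for every $0<\delta<\min(1,\nu_0/3)$, with probability at least $1-2\eps^A$,
\[
\frac1R\sum_{\xi\in\Z_R}\beta(\xi)\big(\mathsf S(\eps^{-2+\delta},\xi)-\psi(\eps^\delta,\xi)\big)=(c_*+o(1))\,\eps^{3\delta}\qquad\text{as }\eps\to0.
\]
Consequently, for any $\tau_0,\nu>0$, the probability that the solution exists and satisfies
\[
\sup_{0\le\tau\le\tau_0}\Big|\frac1R\sum_{\xi\in\Z_R}\beta(\xi)\big(\mathsf S(\eps^{-2}\tau,\xi)-\psi(\tau,\xi)\big)\Big|\le\eps^\nu
\]
tends to zero.
\end{theorem}

The hypothesis holds, for instance, if the two lower waves of some triad are present initially and the third is absent. The failure is not a finite-size effect, since $R$ may be any power of the kinetic time. Nor is it caused by the degenerate triad, which our data avoid.

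We do not reach times $\tau\approx1$. Thus Theorem \ref{thm2} rules out every power rate of convergence, but it does not formally rule out convergence to \eqref{WKE} at a slower rate. Since the coefficient $\mathcal D[\varphi]$ does not depend on $\eps$, we expect that there is no convergence at all.

\subsection{Water waves and wave turbulence}
The kinetic theory of surface waves goes back to Hasselmann \cite{Has}; see \cite{Naz} for the physical background. For the cubic Schr\"odinger equation in higher dimensions, the kinetic equation was justified on increasing time scales in \cite{BGHS,CG,DH1}. Deng and Hani \cite{DH2} reached the kinetic time, and their proof gives a power rate. Three-wave models in higher dimensions are treated in \cite{ST,Ma}.

In one dimension the diagrammatic counting is less favorable, and the results of Vassilev \cite{Va} and Vassilev--Wu \cite{VW} stop at a fixed power below the kinetic time. Quasilinear equations also lose derivatives. Deng, Ionescu and Pusateri \cite{DIP1,DIP2} overcame this for pure gravity waves and propagated randomness up to time $\eps^{-8/3+}$, where the four-wave kinetic scale is $\eps^{-4}$. L\"u \cite{Lu} obtained the first kinetic correction for a quasilinear MMT model, again at a fixed power below the kinetic time. For \eqref{WW} on a fixed torus, Berti, Feola and Franzoi \cite{BFF} proved a lifespan of order $\eps^{-2}$. Their result concerns small total energy and uses that only finitely many triads lie on the lattice. We know of no earlier result that connects \eqref{WW} with \eqref{WKE}.

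Formal corrections to wave kinetic equations are studied in \cite{RS}. The closest physical precedent for Theorem \ref{thm2} is the work of Berezinskii \cite{Ber} on a particle in a one-dimensional random potential. There, interference diagrams invalidate the linear Boltzmann equation at the mean free time. The defect \eqref{defect} is a nonlinear effect of the same kind.

\subsection{Main difficulties and ideas of the proof}

\subsubsection{Propagation of randomness}
We do not estimate Feynman diagrams of high order. Instead we bound the derivative of each Picard iterate with respect to the Gaussians, as an operator into $L^2$. The Gaussian Poincar\'e inequality turns this into bounds on wave packets. Because the three group velocities are distinct, these in turn control the derivative of the next iterate. Applied three times, the same inequality shows that the cubic terms only produce a real frequency shift. Iterated Poincar\'e inequalities are used in this way in \cite{AW}, and related ideas appear in mean-field theory \cite{Du}. A deterministic shift that depends on time and frequency is also used in \cite{DIP2}.

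\subsubsection{The loss of derivatives}
We compare the solution with a long expansion in $L^2$, prove a crude polynomial bound in a high norm, and interpolate. This scheme is close to those of \cite{DIP2,Lu}. For the first step we combine a relative energy \cite{Daf} with a normal form \cite{Sh}. For the second we differentiate in time, as in \cite{CS}. With surface tension, the cubic part of the Hamiltonian gains half a derivative, so no paradifferential calculus is needed.

\subsubsection{The hexagon}
In one dimension a wave belongs to at most two triads. The packets of a triad therefore move along three fixed directions in the $(x,t)$ plane. Any three families of parallel lines satisfy the closure property of Thomsen's hexagon. As a result, the graph $K_{3,3}$ can be drawn with all nine edges along these directions, in a two-parameter family of ways. The corresponding diagram is as large as the diagrams that generate \eqref{WKE}, and its value is $\tau^3\mathcal D[\varphi]$.

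\subsection{Structure of the paper}
Section \ref{sec2} contains the deterministic multilinear estimates. In Section \ref{sec3} we construct an approximate solution from a resonant model. In Section \ref{sec4} we prove the energy estimates. Section \ref{sec5} computes the spectrum of the model, and Section \ref{sec6} completes the proofs.

Implicit constants may depend on $\varphi,\delta,A$, and on parameters $N,\kappa,p$ chosen in terms of these. They never depend on $\eps$ or $R$. We write $a\lessapprox b$ if $a\le C_\theta\eps^{-\theta}b$ for every $\theta>0$. Note that $\eps^{-1}\le T\le\eps^\delta R$.

\section{The Hamiltonian and the resonant manifold}\label{sec2}

\subsection{Expansion of the Hamiltonian}
Functions on $\T_R$ have mean zero. We write $\langle f,g\rangle=\Re\int f\bar g$ and $\|\cdot\|=\|\cdot\|_{L^2}$, and multilinear means real-multilinear. With $J:=-i\Lambda(D)$, the system \eqref{WW} is
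\[
\partial_tu=J\nabla H(u),\qquad H=\frac12\int\phi\, G(h)\phi+\frac12\int h^2+\int\big(\sqrt{1+h_x^2}-1\big).
\]

\begin{lemma}\label{lemH}
Let $2<p<\infty$ and $X:=W^{2,p}(\T_R)$. If $\|u\|_X$ is small, then $H(u)=\frac12\|u\|^2+\sum_{m\ge3}H_m(u,\dots,u)$. The forms $H_m$ are symmetric and translation invariant, and, uniformly in $R\ge1$,
\begin{equation}\label{Hm}
|H_m(z_1,\dots,z_m)|\le C^m\|z_1\|\,\|z_2\|\prod_{j\ge3}\|z_j\|_X .
\end{equation}
\end{lemma}

\begin{proof}
The surface energy is a power series in $h_x$, with $\|h_x\|\le\|u\|$ and $\|h_x\|_{L^\infty}\lesssim\|u\|_X$. For the kinetic energy we work on $\T_R\times(-\infty,0)$, with $\rho=e^{y|D|}h$ and $\mathbf f=\nabla e^{y|D|}\phi$. Plancherel's theorem and a dyadic decomposition give
\[
\|(\nabla\rho,\mathbf f)\|_{L^2}\lesssim\|u\|,\qquad \|(\nabla\rho,\mathbf f)\|_{W^{1,p}}\lesssim\|u\|_X .
\]
The low frequencies are summable here because $p>2$.

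Flatten the domain by $(x,y)\mapsto(x,y+\rho)$. Then $\int\phi\,G(h)\phi$ is the minimum of $\langle(1+\mathbf B)\mathbf g,\mathbf g\rangle$ over $\mathbf g=\mathbf f+\nabla\Psi$ with $\Psi|_{y=0}=0$, where
\[
\mathbf B=\begin{pmatrix}\rho_y&-\rho_x\\-\rho_x&(\rho_x^2-\rho_y)/(1+\rho_y)\end{pmatrix}.
\]
Let $\mathbf P$ be the orthogonal projection onto such gradients $\nabla\Psi$. Since $\mathbf P\mathbf f=0$, the minimizer is $(1+\mathbf P\mathbf B)^{-1}\mathbf f$, and
\[
\int\phi\,G(h)\phi=\|\mathbf f\|^2+\sum_{j\ge0}(-1)^j\langle\mathbf B(\mathbf P\mathbf B)^j\mathbf f,\mathbf f\rangle .
\]
By reflection and the boundedness of the Riesz transforms, $\mathbf P$ is bounded on $L^p$. It is also bounded on the algebra $W^{1,p}\subset L^\infty$, because it commutes with $\partial_x$ and $\Psi_{yy}$ can be read from the equation for $\Delta\Psi$.

Now expand $\mathbf B$ in powers of $\nabla\rho$. There are at most $C^m$ terms of degree $m$. In each of them, we estimate in $W^{1,p}$ from both ends of the chain until we meet the factors containing $z_1$ and $z_2$. Between these two factors we estimate in $L^2$.
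\end{proof}

Write $\nabla H(u)=u+\sum_{m\ge2}Y_m(u,\dots,u)$ with $Y_m$ symmetric, and set $\cN_m:=JY_m$ and $L:=\partial_t-J$. The equation becomes $Lu=\sum_{m\ge2}\cN_m(u,\dots,u)$. For $\sigma\ge0$,
\begin{align}
\|Y_m(z_1,\dots,z_m)\|_{H^\sigma}&\le C_\sigma^m\sum_i\|z_i\|_{H^\sigma}\prod_{j\ne i}\|z_j\|_X,\label{tame}\\
\|Y_m(z_1,\dots,z_m)\|_{H^\sigma}&\le C_l^m\|z_1\|_{H^\sigma}\prod_{j\ge2}\|z_j\|_{W^{2+l,p}},\qquad \sigma\le l\in\mathbb N.\label{leib}
\end{align}
To prove \eqref{tame} for $\sigma>0$, truncate all inputs at frequency $2^n$ and telescope in $n$. The $n$th difference has frequency $O(m2^n)$, and in each of its terms we place the factor of frequency $2^n$ in $L^2$. The bound \eqref{leib} follows from \eqref{Hm}, the Leibniz rule and interpolation.

The first two forms are classical:
\[
H_3=\frac12\int h\big(\phi_x^2-(|D|\phi)^2\big),\quad
H_4=\frac12\int\Big(h|D|\phi\cdot|D|(h|D|\phi)+h^2|D|\phi\cdot\phi_{xx}-\frac{h_x^4}4\Big).
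\]
We decompose multilinear expressions into multipliers acting on $\widehat z_j(\xi_j)^{\iota_j}$, where $\iota_j=\pm$ and $\iota_j=-$ denotes conjugation. The phase of a form is $\Phi=\sum\iota_j\Lambda(\xi_j)$. The phase of an operator is $\Phi=\Lambda(\sum\iota_j\xi_j)-\sum\iota_j\Lambda(\xi_j)$. The symbols of $H_3$ and $H_4$ are real, so those of $\cN_2$ and $\cN_3$ are imaginary.

The symbol of $\phi_x^2-(|D|\phi)^2$ vanishes unless its two frequencies have the same sign. Hence, up to a sign and a constant, the symbol of $H_3$ is
\[
\mathfrak h:=\sqrt{|\xi_{\min}\xi_{\rm mid}|}\,\big/\,\langle\xi_{\max}\rangle,
\]
where the three frequencies are ordered by modulus. It follows that
\begin{equation}\label{H3gain}
|H_3(a,z,z)|\lesssim\|a\|_{H^2}\|z\|_{H^{-1/4}}^2 .
\end{equation}

\subsection{Resonant and nonresonant interactions}
For $I'\subset I$, let $S(I')$ be the set of points $\pm x_\ell(q)$ with $\ell\le\ell_*+1$ and $\pm y_\ell(q)$ with $\ell\le\ell_*$, where $q\in I'$. Fix $\ell_*$ and compact intervals $I_0\Subset I_1\subset I$ such that $\supp\varphi\subset S(I_0)$, and put $S:=S(I_1)$. A triad with two members in $S(I')$ lies in $S(I')$.

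Let $\mathcal T$ be the compact set of triads with $q\in I_1$ and level at most $\ell_*+1$, together with their reflections and permutations. Since $\Lambda$ increases with $|\xi|$, the set $\mathcal T$ contains all three-wave resonances that have nonzero frequencies and one frequency in $S$.

Let $\Theta$ be a smooth symmetric cutoff, equal to $1$ near $\mathcal T$ and supported in its $\kappa$-neighborhood. Let $H_3^r$ be the part of $H_3$ with $\xi_3=\xi_1+\xi_2$ and signs $\pm(+,+,-)$, up to permutations, multiplied by $\Theta$. Set $H_3^{nr}:=H_3-H_3^r$, and split $\cN_2=\cN^r+\cN^{nr}$ accordingly. For small $\kappa$, the three group velocities are distinct on $\supp\Theta$.

\begin{lemma}\label{lemNF}
Let $\widehat a$ be supported in $S$, and let $\mathcal B$ be the form obtained by dividing the symbol of $H_3^{nr}$ by $-i\Phi$. For every $\sigma\in\R$,
\[
\begin{aligned}
|H_3(a,z,z')|+|H^{nr}_3(a,z,z')|&\lesssim\|a\|_{L^\infty}\|z\|_{H^\sigma}\|z'\|_{H^{-1/2-\sigma}},\\
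|\mathcal B(a,z,z')|&\lesssim\|a\|_{L^\infty}\|z\|_{H^\sigma}\|z'\|_{H^{-1-\sigma}} .
\end{aligned}
\]
\end{lemma}

\begin{proof}
Localize the frequency $\xi_1$ of $a$ to a small neighborhood of $S$. Using a partition of unity, regard the symbols as functions of $\xi_1$ and $\zeta\in\{\xi_2,\xi_3\}$. If one of $\xi_2,\xi_3$ is small, we take $\zeta$ to be that one.

For large $\zeta$, the symbol $\mathfrak h$ and its $\xi_1$-derivatives are $O(|\zeta|^{-1/2})$. For small $\zeta$ they are $O(|\zeta|^{1/2})$. In both cases $|\Phi|\gtrsim|\zeta|^{1/2}$ and $|\partial_{\xi_1}^l\Phi|\lesssim|\Phi|$. In the remaining compact region, $|\Phi|\gtrsim1$ on the support of $H_3^{nr}$.

So the symbols in the first line of the lemma are $O(\langle\zeta\rangle^{-1/2})$, and that of $\mathcal B$ is $O(\langle\zeta\rangle^{-1})$. The same holds for all their $\xi_1$-derivatives. A Fourier expansion in $\xi_1$ writes each form as an absolutely convergent superposition of integrals of products. Each product consists of a translate of $a$ and of linear multipliers applied to $z$ and $z'$.
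\end{proof}

Define $B(a,z):=Jb$, where $\langle b,z'\rangle=3\mathcal B(a,z,z')$. The symbol of $B$ is real. By construction,
\begin{align}
\tfrac{d}{dt}\mathcal B(a,z,z')&=H_3^{nr}(a,z,z')+\mathcal B(La,z,z')+\mathcal B(a,Lz,z')+\mathcal B(a,z,Lz'),\label{NF1}\\
LB(a,z)&=\cN^{nr}(a,z)+B(La,z)+B(a,Lz).\label{NF2}
\end{align}

\subsection{Bilinear and counting estimates}
For a normed space $Z$ of functions, let
\[
\|z\|_{\bA(Z)}:=\inf\Big\{\sum_j\|f_j\|_Z:\ z(t)=\sum_je^{i\sigma_jt}e^{-it\Lambda}f_j\text{ on }[0,T],\ \sigma_j\in\R\Big\},
\]
and let $\cI F:=\int_0^te^{-i(t-s)\Lambda}F(s)\,ds$. Everything below also holds on shorter intervals $[0,T']$.

Suppose $Z$ is a Hilbert space on which $e^{it\Lambda}$ is isometric. Expand the even extension of $e^{it\Lambda}z$ in a Fourier series and use the Cauchy--Schwarz inequality. This gives
\[
\|z\|_{\bA(Z)}\lesssim\sup_t\|z\|_Z+\big(T\sup_t\|z\|_Z\,\sup_t\|Lz\|_Z\big)^{1/2}.
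\]
Consequently
\begin{equation}\label{nonres}
\|\cI(LF_1+F_2)\|_{\bA(Z)}\lesssim T^{1/2}\sup_t\big(\|F_1\|_Z+\|LF_1\|_Z\big)+T\sup_t\|F_2\|_Z .
\end{equation}
The scalar case shows that, on $[0,T]$, the function $\int_0^te^{i\sigma s}ds$ is a sum of exponentials whose coefficients have total size $O(\min(T,|\sigma|^{-1}))$.

Fix a Schwartz function $\chi$ with $e^{isx}=\sum_{l\in\Z}\chi(x-l)e^{ils}$ for $s\in[0,1]$. The Fourier transform of a suitable bump function has this property. For a multilinear multiplier $M$, let $M_l$ be obtained by multiplying its symbol by $\chi(T\Phi-l)$. Then
\[
e^{it\Lambda}M(e^{-it\Lambda}f_1,\dots)=\sum_le^{ilt/T}M_l(f_1,\dots)\qquad\text{on }[0,T].
\]
Put $\gamma_l:=\langle l/T\rangle^{-2}$. We have $\sum_l\gamma_l\min(T,|\sigma+l/T|^{-1})\lesssim T\log T$, uniformly in $\sigma$. This gives the following transfer principle. If $\|M_l(f_1,\dots)\|_Z\le K\gamma_l\prod\|f_i\|_{Z_i}$ for all $l$, then
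\begin{equation}\label{transfer}
\sup_{\sigma\in\R}\big\|\cI\big(e^{i\sigma t}M(z_1,\dots)\big)\big\|_{\bA(Z)}\lesssim KT\log T\prod\|z_i\|_{\bA(Z_i)} .
\end{equation}

Let $P_Q$ be a smooth partition of unity in frequency, adapted to intervals $Q$ of length $1/T$. Define the wave packet norm $[a]:=T^{1/2}\sup_Q\|P_Qa\|_{L^\infty}$.

\begin{lemma}\label{lemBil}
If $M$ is $\cN^r$, or any smooth bilinear multiplier with the same signs and support, then $\|M_l(a,z)\|\lesssim T^{-1/2}\gamma_l\,[a]\,\|z\|$.
\end{lemma}

\begin{proof}
Localize $a$ to an interval $Q$ and $z$ to an interval $Q'$. The output then lies in $O(1)$ intervals. On $Q\times Q'$ the symbol is smooth at scale $1/T$. Expanding it in a Fourier series, we find that this block has norm
\[
\lesssim\gamma_l\,\langle T\Phi(Q,Q')-l\rangle^{-2}\,T^{-1/2}[a].
\]
Let the frequency of $a$ vary, with either the frequency of $z$ or the output frequency fixed. In both cases the derivative of $\Phi$ is a difference of two group velocities, so it is bounded away from zero. The lemma follows from Schur's test.
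\end{proof}

\begin{lemma}\label{lemCount}
Let $\Phi$ be the phase of a trilinear operator, and let $\sigma\in\R$. The number of triples in $(S\cap\Z_R)^3$ with $|\Phi-\sigma|\le1/T$ is $O(R^3T^{-1}\log^2T)$.
\end{lemma}

\begin{proof}
Let $d\ge1/T$ be dyadic. Consider the triples for which the largest difference of the velocities $\Lambda'(\xi_j)$ is at most $d$ and, unless $d\approx1/T$, at least $d/2$. By symmetry we may assume that this difference is $|\Lambda'(\xi_1)-\Lambda'(\xi_2)|$.

The only zeros $\pm\xi_*$ of $\Lambda''$ are simple. So, for fixed $\xi_3$, both $\xi_1$ and $\xi_2$ lie in $O(1)$ intervals of length $\lesssim\min(d^{1/2},d/||\xi_3|-\xi_*|)$. Since $R\ge T$, the pair $(\xi_3,\iota_1\xi_1+\iota_2\xi_2)$ takes $O(R^2d\log T)$ values.

Once this pair is fixed, $\Phi$ is a piecewise algebraic function of $\xi_1$, of bounded degree, with derivative $\pm(\Lambda'(\xi_1)-\Lambda'(\xi_2))$. This leaves $O(R/(Td))$ choices of $\xi_1$. It remains to sum over $d$.
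\end{proof}

\section{Approximate solutions: set-up and probabilistic estimates}\label{sec3}

\subsection{Stationary fields}
Fix a large integer $N\ge7$. A \emph{field} is a random function $z$ on $\T_R$ with the following properties.
\begin{itemize}
\item Its Fourier support is bounded independently of $\eps$, and $\widehat z(0)=0$.
\item Its Fourier coefficients are polynomials of degree at most $N$ in $(g,\bar g)$.
\item Replacing each $g_\xi$ by $e^{i\xi y}g_\xi$ translates $z$ by $y$.
\end{itemize}
Fields are stationary and centered. Let $dz$ be the differential of $z$ with respect to $g$, and set
\[
\|z\|_{\cL}^2:=\E|z(0)|^2=(2\pi R)^{-1}\E\|z\|^2,\qquad
\|z\|_{\cP}^2:=\E\|dz\|^2_{\ell^2\to L^2}.
\]
In the spaces $\bA(\cL)$ and $\bA(\cP)$, the coefficients $f_j$ are taken with the same degree and Fourier support as the function they represent.

We use two standard facts about Gaussian measures. The first is the Poincar\'e inequality $\operatorname{Var}f\lesssim\E|df|^2$. The second is that all moments of a polynomial of bounded degree, with values in any normed space, are comparable, with constants independent of the space \cite{Bor}.

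By stationarity, all moments of $\|z\|_{W^{l,p}}$ are $O(R^{1/p}\|z\|_\cL)$. Since $p$ is arbitrary, Lemmas \ref{lemH} and \ref{lemNF} give
\begin{equation}\label{algebra}
\|\cN_m(z_1,\dots,z_m)\|_\cL\lessapprox\prod\|z_j\|_\cL,\qquad \|B(a,z)\|_\cL\lessapprox\|a\|_\cL\|z\|_\cL .
\end{equation}

The Poincar\'e inequality gives $\E|\langle z,f\rangle|^2\lesssim\|z\|_\cP^2\|f\|^2$ for deterministic $f$. In particular,
\begin{equation}\label{poinc}
\E|\widehat z(\xi)|^2\lesssim R\|z\|_\cP^2,\qquad \|z\|_\cL\lesssim\|z\|_\cP,\qquad \|P_Qz\|_\cL\lesssim T^{-1/2}\|z\|_\cP .
\end{equation}
Bound $\|P_Qz\|_{L^\infty}$ by $\|P_Qz\|_{L^p}$ with $p$ large, and sum the $p$th powers over the $O(T)$ intervals $Q$. We find that all moments of $[z]$ are $\lessapprox\|z\|_\cP$.

We have $dM_l(a,z)=M_l(a,dz)+M_l(da,z)$. So Lemma \ref{lemBil}, H\"older's inequality and \eqref{transfer} imply
\begin{equation}\label{bilfield}
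\|\cI\cN^r(a,z)\|_{\bA(Z)}\lessapprox T^{1/2}\|a\|_{\bA(\cP)}\|z\|_{\bA(Z)},\qquad Z\in\{\cL,\cP\}.
\end{equation}

A \emph{contraction} of a trilinear expression $M(z_1,z_2,z_3)$ is obtained by replacing one tensor product $z_i\otimes z_j$ by its expectation. Let $\wick M$ denote $M$ minus its three contractions.

\begin{lemma}\label{lemWick}
Let $M$ be a trilinear multiplier whose symbol is bounded and vanishes at zero output frequency. For fields with Fourier support in $S$,
\[
\|\cI\,\wick M(z_1,z_2,z_3)\|_{\bA(\cL)}\lessapprox T^{1/2}\prod\|z_i\|_{\bA(\cP)} .
\]
\end{lemma}

\begin{proof}
The value of $M_l(f_1,f_2,f_3)$ at $x=0$ is a trilinear form $\mathfrak m$ on $L^2$. By Lemma \ref{lemCount}, its Hilbert--Schmidt norm satisfies
\[
\|\mathfrak m\|_{HS}^2\lesssim R^{-3}\sum|\chi(T\Phi-l)|^2\lessapprox T^{-1}\gamma_l^2 .
\]
The random variable $\wick{\mathfrak m}(f_1,f_2,f_3)$ is centered. Its differential is the sum of $\mathfrak m(f_1\otimes f_2-\E f_1\otimes f_2,df_3)$ and two similar terms. We apply the Poincar\'e inequality, H\"older's inequality and the comparison of moments. The contribution of the displayed term to the second moment is then at most a constant times
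\[
\|f_3\|_\cP^2\sum_e\operatorname{Var}\mathfrak m(f_1,f_2,e),
\]
where $e$ runs over a real orthonormal basis of $L^2$. Applying the same argument twice more, we obtain $\E|\wick{\mathfrak m}(f_1,f_2,f_3)|^2\lesssim\|\mathfrak m\|_{HS}^2\prod\|f_i\|_\cP^2$. The lemma now follows from \eqref{transfer}.
\end{proof}

\subsection{The resonant model}
In this subsection we work with formal power series in $\eps$, up to degree $N$, with $T$ and $R$ held fixed. Let $\widetilde u=\sum\eps^nu_n$ be the formal solution of \eqref{WW}--\eqref{data}.

For functions with Fourier support in $S$, let $\mathcal C$ be the trilinear multiplier given by
\[
\mathcal C(v,v,v):=\cN_3(v,v,v)+2\cN_2(v,B(v,v))-2B(v,\cN^r(v,v)).
\]
Its symbol is bounded and imaginary. Suppose that $v$ is a field whose parts of positive and negative frequency are independent. Then the only nonzero covariances are $\E|\widehat v(\xi)|^2$. The contractions of $\mathcal C(v,v,v)$ therefore add up to $-i\Omega(D)v-i\Omega'(D)\bar v$, where
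\begin{equation}\label{Omega}
\Omega(\xi)=\frac1{R^2}\sum_{\xi'}K(\xi,\xi')\,\E|\widehat v(\xi')|^2 ,
\end{equation}
and $\Omega'$ is given by a similar formula.

The kernels are real and bounded, and $K$ is H\"older continuous of order $1/2$ on $S\times S$. Indeed, it can be singular only where an intermediate frequency $\zeta=\xi\pm\xi'$ vanishes. The symbol of $\cN_3$ depends on $\zeta$ only through $|\zeta|$. On either side of $\zeta=0$, the relevant symbols of $\cN_2$ and $B$ are smooth functions of $\xi$ and $|\zeta|^{1/2}$, and they vanish at $\zeta=0$.

We define $v=\sum\eps^nv_n$ by the \emph{resonant model}
\begin{equation}\label{model}
Lv=\cN^r(v,v)-i\Omega(t,D)v,\qquad v(0)=u(0),
\end{equation}
where $\Omega$ is given by \eqref{Omega} for $v(t)$. This determines the fields $v_n$ recursively. Since $\Omega$ is deterministic, the parts of positive and negative frequency remain independent. Also $v_n$ has the parity of $n$ as a function of $g$, so $\Omega$ contains only even powers of $\eps$.

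If a triple in $\supp\Theta$ has two members in $S(I')$, with $I'\subset I_1$, then the third lies in $S(I'')$. Here $I''$ is a $C\kappa$-neighborhood of $I'$. We choose $\kappa$ so small, in terms of $N$, that all $v_n$ with $n\le N$ have Fourier support in $S$.

We say that a series $\sum\eps^nz_n$ has \emph{order} $m$ in a given norm if $\|z_n\|\lessapprox T^{(n-m)/2}$ for $n\le N$. Orders add under products, and a factor $T^{1/2}$ lowers the order by one.

\begin{proposition}\label{propApp}
The series $v$ has order $1$ in $\bA(\cP)$. The series $\widetilde u-v$, $Lv$ and $L\widetilde u$ have order $2$ in $\cL$, uniformly on $[0,T]$.
\end{proposition}

\begin{proof}
We argue by induction on the degree. This is legitimate because the coefficient of $\eps^n$ in each nonlinear term involves only lower coefficients.

\textbf{Step 1: the model.} The linear term $v_1$ is bounded in $\bA(\cP)$. By \eqref{bilfield}, $\cI\cN^r(v,v)$ has order $1$. By \eqref{poinc} and \eqref{Omega}, $\Omega$ is a sum of exponentials in $t$ with coefficients in $L^\infty_\xi$, and the sum of their norms has order $2$. The integral $\cI$ costs a factor $T$, so $\cI(\Omega v)$ has order $1$. This proves the claim for $v$.

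By \eqref{algebra}, $Lv$ has order $2$ in $\cL$. Hence $\partial_t\Omega'$ has order $3$ in $L^\infty_\xi$.

\textbf{Step 2: the remainder.} Write $\widetilde u=v+B(v,v)+w$. The term $B(v,v)$ has order $2$ in $\cL$. By \eqref{NF2} and \eqref{model},
\begin{equation}\label{eqw}
Lw=2\cN^r(v,w)+2\cN^{nr}(v,w)+\wick{\mathcal C}(v,v,v)-i\Omega'\bar v+\mathcal F,\qquad w(0)=-B(v,v)(0),
\end{equation}
where
\[
\mathcal F=\cN_2(\widetilde u-v,\widetilde u-v)+\cN_3(\widetilde u,\widetilde u,\widetilde u)-\cN_3(v,v,v)+\sum_{m\ge4}\cN_m(\widetilde u,\dots,\widetilde u)+2B(v,i\Omega v).
\]
We claim that $w$ has order $2$ in $\bA(\cL)$ and that $Lw$ has order $3$ in $\cL$. By \eqref{algebra} and the induction hypothesis, $\mathcal F$ has order $4$ and the right side of \eqref{eqw} has order $3$. This gives the claim for $Lw$.

Now apply $\cI$ to \eqref{eqw}. The first and third terms give order $2$, by \eqref{bilfield} and Lemma \ref{lemWick}. The other terms have the form $LF_1+F_2$, where $F_1$ and $LF_1$ have order $3$ and $F_2$ has order $4$. For $\cN^{nr}(v,w)$ this is \eqref{NF2}. For $\Omega'\bar v$ it follows from
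\[
L\big((2i\Lambda)^{-1}\Omega'\bar v\big)=\Omega'\bar v+(2i\Lambda)^{-1}\big(\partial_t\Omega'\,\bar v+\Omega'\,\overline{Lv}\big).
\]
So these terms also give order $2$, by \eqref{nonres}. Finally, the claim for $L\widetilde u$ follows from \eqref{algebra}.
\end{proof}

\subsection{The good event}
Set
\[
U:=\sum_{n\le N}\eps^nu_n,\qquad V:=\sum_{n\le N}\eps^nv_n,\qquad \mathcal R:=\partial_tU-J\nabla H(U),\qquad \eta:=\eps^{1-\delta/8}.
\]
Fix $p$ so large that $R^{1/p}\le\eps^{-\delta/100}$. Note that $\eta^2T=\eps^{3\delta/4}$.

\begin{lemma}\label{lemGood}
Given $A'$, if $N$ is large enough, then the following hold for all $t\in[0,T]$, on an event $\mathcal G$ of probability at least $1-\eps^A$:
\begin{equation}\label{good}
\begin{gathered}
\|U\|_{W^{10,p}}+\|V\|_{W^{10,p}}+\|V\|_{\bA([\cdot])}\le\eta,\qquad \|U\|_{H^{12}}\le R,\\
\|U-V\|_X+\|LV\|_X+\|\partial_tU-JV\|_X\le\eta^2,\qquad \|\mathcal R\|_{H^3}\le\eps^{A'}.
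\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $\eps T^{1/2}=\eps^{\delta/2}$. All bounds except the last therefore follow from Proposition \ref{propApp} and Chebyshev's inequality with high moments. To make them uniform in time, we take a union bound over a polynomially fine grid of times. This suffices because the time derivatives are polynomially bounded.

In the same way we may arrange that $\|\eps^nu_n\|_X\le\eps^{n\delta/2}$ and $\|\eps^nu_n\|_{H^{12}}\le R\eps^{n\delta/2}$. The function $-\mathcal R$ is the sum of the terms $\cN_m(\eps^{n_1}u_{n_1},\dots,\eps^{n_m}u_{n_m})$ with $n_i\le N<\sum n_i$. Hence \eqref{tame} gives $\|\mathcal R\|_{H^3}\lesssim R\eps^{N\delta/2}$.
\end{proof}

\section{A priori energy estimates}\label{sec4}

In this section we assume \eqref{good}. We let $u$ be a smooth solution on $[0,T']\subset[0,T]$ with $u(0)=U(0)$. From now on $w:=u-U$, and we make the bootstrap assumption
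\begin{equation}\label{boot}
\sup_{[0,T']}\|w\|_{H^{47/4}}\le\eps^2 .
\end{equation}
In particular $\|w\|_X\lesssim\eta^2$ and $\|u\|_{W^{10,p}}\lesssim\eta$.

\subsection{The relative energy}

\begin{proposition}\label{propL2}
We have $\mathsf m:=\sup_{[0,T']}\|w\|\lesssim T\eps^{A'}$.
\end{proposition}

\begin{proof}
We may assume that $\mathsf m\ge T\eps^{A'}$, so that $\|\mathcal R\|\le\mathsf m/T$. Note that $\eta^2\le1/T$. By Lemmas \ref{lemH} and \ref{lemNF},
\begin{equation}\label{Lw}
Lw=2\cN_2(V,w)+\mathcal F'-\mathcal R,\qquad
\|\cN_2(V,w)\|_{H^{-1}}\lesssim\eta\mathsf m,\qquad \|\mathcal F'\|_{H^{-3/2}}\lesssim\eta^2\mathsf m .
\end{equation}

\textbf{Step 1: bounded frequencies.} Let $P$ be the projection onto a fixed interval of frequencies that contains all those occurring in $\supp\Theta$. By \eqref{Lw} and \eqref{NF2},
\[
LPw=2\cN^r(V,Pw)+2LPB(V,w)+F_2,\qquad \|F_2\|\lesssim\mathsf m/T .
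\]
Both $PB(V,w)$ and $LPB(V,w)$ are $O(\eta\mathsf m)$ in $L^2$. Lemma \ref{lemBil}, \eqref{transfer} and \eqref{nonres} give
\[
\|Pw\|_{\bA(L^2)}\lesssim\eta T^{1/2}\log T\,\|Pw\|_{\bA(L^2)}+\mathsf m .
\]
Hence $\|Pw\|_{\bA(L^2)}\lesssim\mathsf m$.

\textbf{Step 2: the energy identity.} Let
\[
\mathcal E:=H(u)-H(U)-\langle\nabla H(U),w\rangle .
\]
By \eqref{Hm}, $\mathcal E\approx\|w\|^2$. Since $H(u)$ is conserved and $J$ is antisymmetric,
\[
\begin{aligned}
\frac{d\mathcal E}{dt}&=\big\langle\partial_tU,\nabla H(u)-\nabla H(U)-D\nabla H(U)w\big\rangle-\big\langle\mathcal R,\nabla H(u)-\nabla H(U)\big\rangle\\
&=3H_3(JV,w,w)+O(\eta^2\mathsf m^2+\eps^{A'}\mathsf m).
\end{aligned}
\]

For the resonant part, $H_3^r(JV,w,w)=H_3^r(JV,Pw,Pw)$. Expand the last factor as in the definition of $\bA(L^2)$. Then Lemma \ref{lemBil}, \eqref{transfer} and Step 1 bound the time integral by $C\eta T^{1/2}\log T\,\mathsf m^2$.

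For the nonresonant part, let $w'$ be the part of $w$ with frequencies $|\xi|\le\eta^{-2}$. We have $\|w-w'\|_{H^{-1/2}}\le\eta\mathsf m$. So, by Lemma \ref{lemNF}, we can replace $w$ by $w'$ in $H_3^{nr}(JV,w,w)$ with an error $O(\eta^2\mathsf m^2)$. Next, \eqref{Lw} gives
\[
\|Lw'\|_{H^{-1}}\lesssim\eta\mathsf m+\eta^{-1}\cdot\eta^2\mathsf m+\mathsf m/T\lesssim\eta\mathsf m .
\]
Therefore \eqref{NF1} and Lemma \ref{lemNF} yield
\[
H_3^{nr}(JV,w',w')=\tfrac d{dt}\mathcal B(JV,w',w')+O(\eta^2\mathsf m^2),\qquad |\mathcal B(JV,w',w')|\lesssim\eta\mathsf m^2 .
\]
Integrating in time, we get $\mathsf m^2\lesssim\eta T^{1/2}\log T\,\mathsf m^2+T\eps^{A'}\mathsf m$. The first term on the right can be absorbed.
\end{proof}

\subsection{The high-order energy}

\begin{proposition}\label{propHigh}
There is an absolute constant $C_1$ such that $\sup_{[0,T']}\|u\|_{H^{12}}\le R^{C_1}$.
\end{proposition}

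\begin{proof}
In this proof, all exponents of $R$ are absolute.

\textbf{Step 1: time derivatives.} We claim that, for $0\le a\le8$,
\begin{equation}\label{ell}
\|\partial_t^au\|_{H^{47/4-3a/2}}\le R^C,\qquad
\|\partial_t^au-J^au\|_{H^{12-3a/2}}\lesssim\eta\|u\|_{H^{12}}+R^C .
\end{equation}
For $a=0$ this follows from \eqref{boot}. To pass from $a$ to $a+1$, note that $\partial_t^{a+1}u-J\partial_t^au$ is a sum of terms $JY_m(\partial_t^{a_1}u,\dots,\partial_t^{a_m}u)$ with $\sum a_i=a$. We must estimate $Y_m$ in $H^\sigma$, for $\sigma=47/4-3a/2$ and $\sigma=12-3a/2$.

If all $a_i\le5$, then all factors belong to $H^3\subset X$, and we use \eqref{tame}. If $a_1\ge6$, then $\sigma\le3$ and the other $a_i$ are at most $1$, and we use \eqref{leib} with $l=3$. The factor placed in $H^\sigma$ is $O(R^C)$, unless $\sigma=12-3a/2$ and this factor carries all $a$ derivatives. In that case the other factors are undifferentiated and contribute $O(\eta)$. The series in $m$ converge because all but at most $a$ factors are $O(\eta)$. This proves \eqref{ell}.

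We also have $\|\partial_tu\|_X\lesssim\eta$. Indeed, $\partial_tU$ obeys this bound, and $\|\partial_tw\|_{H^3}\lesssim\|w\|_{H^{9/2}}+\|\mathcal R\|_{H^3}$ by \eqref{leib}.

\textbf{Step 2: the energy identity.} Let $z:=\partial_t^8u$, and define $F_1,F_2$ by
\[
\partial_t^8\nabla H(u)=D\nabla H(u)z+F_1,\qquad \partial_tF_1=8D^2\nabla H(u)[\partial_tu,z]+F_2 .
\]
In each term of $F_1$ and $F_2$, one factor carries at most seven time derivatives and the others carry at most four. So $\|F_1\|+\|F_2\|\le R^C$, by \eqref{Hm} and \eqref{ell}.

Since $\partial_tz=J\partial_t^8\nabla H(u)$, we have $\langle\partial_t^8\nabla H(u),\partial_tz\rangle=0$. This can be written as
\[
\frac d{dt}\Big(\frac12D^2H(u)[z,z]+\langle F_1,z\rangle\Big)=\frac{17}2D^3H(u)[\partial_tu,z,z]+\langle F_2,z\rangle .
\]
Here $D^2H(u)[z,z]\approx\|z\|^2$, and
\[
D^3H(u)[\partial_tu,z,z]=6H_3(\partial_tu,z,z)+O(\eta^2\|z\|^2).
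\]
The cubic term is $O(R^C)$, by \eqref{H3gain} and \eqref{ell}. Since $\eta^2T\le1$, Gronwall's inequality gives $\|z\|\le R^C$. The conclusion follows from \eqref{ell} with $a=8$.
\end{proof}

\section{The spectrum of the resonant model}\label{sec5}

We first smooth the frequency shift. Extend $K$ to a compactly supported $C^{1/2}$ function that vanishes near $\xi=0$, and mollify it in $\xi$ at a scale $\mu\in[\eps^{1/2},1]$. Let $\Omega^\mu$ be given by \eqref{Omega}, with the mollified kernel and with the same $v$. Let $v^\mu$ solve \eqref{model} with the prescribed shift $\Omega^\mu$.

The series $\mu^{-1/2}(\Omega-\Omega^\mu)$ has order $2$. Repeating Step 1 of Proposition \ref{propApp} for the difference, we see that
\begin{equation}\label{moll}
v^\mu\ \text{ and }\ \mu^{-1/2}(v-v^\mu)\ \text{ have order $1$ in }\bA(\cP).
\end{equation}
Write $R^{-1}\E|\widehat{v^\mu}(t,\xi)|^2=\sum_j\eps^{2+2j}\,\mathsf S_j(t,\xi)$, and let $\sum_j\tau^j\psi_j$ be the Taylor series of $\psi$.

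\begin{proposition}\label{propSpec}
There is an absolute constant $C_0\ge1$ such that, for $j\le3$, $t\in[0,T]$ and $\xi\in\Z_R$,
\[
\big|\mathsf S_j(t,\xi)-t^j\psi_j(\xi)-\mathbf 1_{j=3}\,t^3\mathcal D[\varphi](\xi)\big|\lessapprox\mu^{-C_0}T^{j-1}+T^{j-1/6}.
\]
\end{proposition}

The rest of this section is the proof. By reflection, it suffices to treat positive frequencies.

\subsection{Diagrams}
For $k>0$, put $a_k:=R^{-1/2}\widehat{v^\mu}(k)$ and $a_{-k}:=\overline{a_k}$. Extend $\varphi|_{(0,\infty)}$ evenly and $\Omega^\mu|_{(0,\infty)}$ oddly, and let $\omega(k):=\sgn(k)\Lambda(k)$. For functions of positive frequency,
\[
H_3(u,u,u)=\frac14\Re\int\langle D\rangle^{-1}\bar u\,(|D|^{1/2}u)^2 .
\]
The model therefore becomes
\begin{equation}\label{real}
\partial_ta_k+i\big(\omega(k)+\Omega^\mu(t,k)\big)a_k=-\frac{i\omega(k)}{2\sqrt R}\sum_{k'+k''=k}Wa_{k'}a_{k''},\qquad W:=\frac{\Theta\,\mathfrak h}{4\pi}.
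\end{equation}
The function $W$ is smooth, real, even and symmetric in $(-k,k',k'')$. On triads in $\mathcal T$ it satisfies
\begin{equation}\label{WG}
2\pi W^2\omega_1\omega_2\omega_3=\Gamma .
\end{equation}

Iterating Duhamel's formula expresses $a_k$ as a sum over binary trees. Wick's theorem then writes $\E[a_k(t)\overline{a_k(s)}]$ as a sum over graphs with cubic vertices and two external legs. Each line is either an edge of a tree (a retarded propagator) or a pair of leaves (a covariance). Frequency is conserved at each vertex. A graph with $2j$ vertices is $O(\eps^{2+2j})$ as a formal series. The \emph{closure} of a graph is obtained by joining its external legs. It has no bridge, because $W$ vanishes near zero frequency.

We use the Dyson--Wyld rearrangement of this series \cite{Wyld,ZL}, which is an identity of formal power series. Consider a subgraph that contains no external leg and is attached by two lines. Every vertex is joined to a root by retarded lines, so one or both of these two lines is a retarded line leaving the subgraph. Summing all such insertions replaces the bare lines by the full response and the full covariance. What remains are two self-energies, $\Sigma$ and $\Pi$, corresponding to the two cases. Each is a sum over \emph{skeletons}, that is, graphs whose closure is $3$-edge-connected. There is one closed skeleton with two vertices, namely a triple edge. All the others are simple graphs.

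\begin{lemma}\label{lemGraph}
Suppose that a simple cubic graph with at most six vertices carries frequencies such that $W\ne0$ at every vertex. Then it is $K_{3,3}$, and all its vertices belong to triads of the same level.
\end{lemma}

\begin{proof}
For small $\kappa$, each line has a well-defined label $x_\ell$ or $y_\ell$. Each vertex has a level $\ell$ and a sign, its frequencies being close to $\pm(y_\ell,x_\ell,-x_{\ell+1})$. Adjacent vertices of the same level have opposite signs.

At the highest level $\ell$, the lines $y_\ell$ and $x_{\ell+1}$ cannot lead to another level. They form even cycles, so this level has at least four vertices. The same holds at the lowest level, using the lines $y_\ell$ and $x_\ell$. Hence there is only one level, and the graph is bipartite. The only simple bipartite cubic graph with at most six vertices is $K_{3,3}$.
\end{proof}

It follows that, for $j\le3$,
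\begin{equation}\label{split}
\mathsf S_j(t,k)=\fc_j(t,t,k)+\mathbf 1_{j=3}\,\mathsf H(t,k).
\end{equation}
Here $\fc_j$ collects the graphs generated by the triple edge. The term $\mathsf H$ collects the graphs whose closure is $K_{3,3}$, with bare lines and no shift.

\subsection{The kinetic terms}\label{sec:melon}
Remove the factor $e^{-i\omega(k)(t-s)}$ from the covariance and from the response. The graphs generated by the triple edge then sum to series $\fc=\sum\eps^{2+2j}\fc_j$ and $\fg=\sum\eps^{2j}\fg_j$. They solve the direct interaction equations \cite{Kr,Wyld}
\begin{equation}\label{DIA}
\begin{gathered}
(\partial_t+i\Omega^\mu)\fg(t,s)=\int_s^t\Sigma(t,r)\fg(r,s)\,dr,\qquad \fg(s,s)=1,\\
\fc(t,s)=\eps^2\varphi\,\fg(t,0)\overline{\fg(s,0)}+\int_0^t\!\int_0^s\fg(t,r)\Pi(r,r')\overline{\fg(s,r')}\,dr'dr,
\end{gathered}
\end{equation}
at each frequency $k$. With $\Phi=\omega(k)-\omega(k')-\omega(k'')$, the self-energies are
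\[
\begin{aligned}
\Sigma(t,r,k)&=-\frac{\omega(k)}R\sum_{k'+k''=k}W^2e^{i(t-r)\Phi}\,\omega(k')\,\fg(t,r,k')\,\fc(t,r,k''),\\
\Pi(t,r,k)&=\frac{\omega(k)^2}{2R}\sum_{k'+k''=k}W^2e^{i(t-r)\Phi}\,\fc(t,r,k')\,\fc(t,r,k'').
\end{aligned}
\]
Summing over $k'\in\Z_R$, we use these formulas to define $\fc$ and $\fg$ for all real $k$. They imply $\fc(s,t)=\overline{\fc(t,s)}$ and
\begin{equation}\label{DIA2}
(\partial_t+i\Omega^\mu)\fc(t,s)=\int_0^t\Sigma(t,r)\fc(r,s)\,dr+\int_0^s\Pi(t,r)\overline{\fg(s,r)}\,dr .
\end{equation}

Write $f=O^*(b)$ if $|\partial_k^lf|\lessapprox\mu^{-C_l}b$ for all $l$, with absolute constants $C_l$. The coefficient of $\eps^{2j}$ in $\Omega^\mu$ is $O^*(T^{j-1})$.

On $\supp W$ we have $|\partial_{k'}\Phi|\gtrsim1$. Let $f(k,k')$ be an amplitude that is $O^*(1)$ in both variables, and let $|s|\le T\ll R$. Poisson summation and integration by parts in $k'$ give
\begin{equation}\label{bubble}
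\frac1R\sum_{k'}W^2e^{is\Phi}f=\int W^2e^{is\Phi}f\,dk'+O^*(R^{-3})=O^*(\langle s\rangle^{-3}).
\end{equation}

We have $\fc_0=\varphi$ and $\fg_0=1$. We claim that, for $1\le j\le3$,
\begin{equation}\label{ind}
\fc_j,\ \fg_j=O^*(T^j),\qquad \partial_t\fc_j,\ \partial_s\fc_j,\ \partial_t\fg_j=O^*(T^{j-1}).
\end{equation}
Assume this for indices below $j$. By \eqref{bubble}, the coefficient of $\eps^{2j}$ in $\Sigma$ and the coefficient of $\eps^{2+2j}$ in $\Pi$ are $O^*(T^{j-1}\langle t-r\rangle^{-3})$. Then \eqref{ind} for the index $j$ follows from \eqref{DIA} and \eqref{DIA2}.

Since $\Omega^\mu$ is real, it drops out on the diagonal:
\[
\frac d{dt}\fc(t,t)=2\Re\int_0^t\big(\Sigma(t,r)\fc(r,t)+\Pi(t,r)\overline{\fg(t,r)}\big)\,dr .
\]
Take the coefficient of $\eps^{2+2j}$. Replace every $\fc(t,r)$ and $\fc(r,t)$ by $\fc(t,t)$, and every $\fg(t,r)$ by $1$. By \eqref{ind} and \eqref{bubble}, the error is $O^*(T^{j-2})$. Next replace the sums by integrals, and extend the $r$-integral to $(-\infty,t)$. This costs $O^*(T^{j-1}\langle t\rangle^{-2})$.

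The amplitudes are now real, and $2\Re\int_0^\infty e^{is\Phi}ds=2\pi\delta_0(\Phi)$. We are left with the coefficient of $\eps^{2+2j}$ in
\[
\pi\omega(k)\int W^2\delta_0(\Phi)\big[\omega(k)\fc(k')\fc(k'')-\omega(k')\fc(k'')\fc(k)-\omega(k'')\fc(k')\fc(k)\big]\,dk',
\]
where $\fc=\fc(t,t)$. By \eqref{WG}, this is $\mathcal Q[\fc]$ with each triad weighted by $\Theta^2$. It is a bounded quadratic map on bounded functions, and it agrees with $\mathcal Q$ on functions supported in $S(I_0)$. Integrating in $t$ and using induction on $j$, we conclude that
\begin{equation}\label{melon}
|\fc_j(t,t,k)-t^j\psi_j(k)|\lessapprox\mu^{-C_0}T^{j-1},\qquad j\le3 .
\end{equation}

\subsection{The hexagon}
In view of \eqref{split} and \eqref{melon}, it remains to show that
\begin{equation}\label{hexgoal}
|\partial_t\mathsf H(t,\xi)-3t^2\mathcal D[\varphi](\xi)|\lessapprox T^{11/6}.
\end{equation}

\textbf{Step 1: the integral.} For either choice of $k=\pm\xi$, equation \eqref{real} gives
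\[
\partial_t\E|a_\xi|^2=\Re\,\frac{i\omega(k)}{\sqrt R}\sum_{k'+k''=-k}W\,\E[a_ka_{k'}a_{k''}].
\]
This places one vertex, the top one, at time $t$. Fix a triad with $k_j=\xi$, and take $k=s_j\xi$. By Lemma \ref{lemGraph}, in the graphs belonging to this triad every line has frequency within $O(\kappa)$ of $\pm k_m$ for some $m\in\{1,2,3\}$. We call $m$ the color of the line.

Up to isomorphism there is exactly one proper $3$-edge-coloring of $K_{3,3}$ with a marked vertex, and it has no nontrivial automorphism. We describe it as follows. The vertices are the permutations $\pi$ of $\{1,2,3\}$, and the identity is the top vertex. The line $(m,i)$ has color $m$ and joins the two permutations with $\pi(m)=i$. It carries a frequency $\zeta_{mi}$ close to $s_mk_m$, and the legs of the vertex $\pi$ have frequencies $\sgn(\pi)\zeta_{m\pi(m)}$.

Conservation of frequency at all six vertices is equivalent to
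\[
\zeta_{11}+\zeta_{22}+\zeta_{33}=0,\qquad \zeta_{mi}=\zeta_{mm}+\vartheta_i-\vartheta_m,\qquad \vartheta_1=0 .
\]
Since $\zeta_{jj}=s_j\xi$ is fixed, there are three free variables in $\Z_R$. These are one more $\zeta_{mm}$, together with $\vartheta_2$ and $\vartheta_3$. Put $\Phi_\pi:=\sum_m\omega(\zeta_{m\pi(m)})$, so that $\sum_\pi\sgn(\pi)\Phi_\pi=0$. Let $t-r_\pi$ be the time of the vertex $\pi$, with $r_{\rm id}=0$.

In the tree expansion, each vertex $\pi\ne{\rm id}$ sends exactly one retarded line to a later vertex. This line carries the factor $i\sgn(\pi)\omega(\zeta)$, where $\zeta$ is its frequency $\zeta_{mi}$. The four other lines carry $\varphi(\zeta)$. Let $\mathfrak a(r,\zeta)$ be the sum of the products of these factors over all such choices.

The factor $1/2$ in \eqref{real} cancels the two orderings of the children of each of these five vertices. The two orderings of $(k',k'')$ give a factor $2$. So the contribution of our triad to $\partial_t\mathsf H$ is
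\begin{equation}\label{hex}
2\Re\,\frac{is_j\omega_j}{R^3}\sum_{\zeta}\Big(\prod_\pi W_\pi\Big)\int_{[0,t]^5}\mathfrak a(r,\zeta)\,e^{ir\cdot\mathbf\Phi}\,dr,\qquad
\mathbf\Phi:=(\sgn(\pi)\Phi_\pi)_{\pi\ne{\rm id}} .
\end{equation}
The cube splits into $5!$ simplices on which the order of the $r_\pi$ is fixed. On each of them, $\mathfrak a$ is smooth in $\zeta$ and independent of $r$.

\textbf{Step 2: the stationary plane.} We use the coordinates $z=(\Phi_{\rm id},\vartheta_2,\vartheta_3)$. At $z=0$ their Jacobian is $d_j$ in absolute value, and $|z|\lesssim\kappa$ on the support of \eqref{hex}. Taylor's formula gives
\[
r\cdot\mathbf\Phi=\lambda_0\Phi_{\rm id}+\sum_{i=2,3}(\lambda_i-c_i\lambda_0)\vartheta_i+O(T|z|^2),
\]
where
\[
\lambda_0:=\sum_\pi\sgn(\pi)r_\pi,\qquad \lambda_i:=\sum_\pi\sgn(\pi)r_\pi c_{\pi^{-1}(i)} .
\]
The determinant of $(\lambda_0,\lambda_2,\lambda_3)$ with respect to $(r_{231},r_{312},r_{321})$ has absolute value $d_1d_3$. So $\mathcal V:=\{\lambda_0=\lambda_2=\lambda_3=0\}$ is a plane. Substitution shows that it is parametrized by $(\alpha,\alpha')$ as in the second row of the following table.
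\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
\pi&132&213&231&312&321\\ \hline
r_\pi&\alpha&\alpha'&\alpha+\frac{d_2}{d_3}\alpha'&\frac{d_2}{d_1}\alpha+\alpha'&\frac{d_2}{d_1}\alpha+\frac{d_2}{d_3}\alpha'\\
\text{colors leading to later vertices}&1&3&1,2&2,3&1,2,3
\end{array}
\]
The third row holds for $\alpha,\alpha'>0$, because $d_2=d_1+d_3$.

The section $\mathcal V\cap[0,t]^5$ is the triangle $\alpha,\alpha'\ge0$, $r_{321}\le t$. Its area in the coordinates $(\alpha,\alpha')$ is $t^2d_1d_3/(2d_2^2)$. Thus
\begin{equation}\label{vol}
\int_{[0,t]^5}\delta_0(\lambda_0)\delta_0(\lambda_2)\delta_0(\lambda_3)\,dr=\frac{t^2}{2d_2^2}.
\end{equation}
On this triangle, and at $z=0$, the table gives
\begin{equation}\label{amp}
\begin{aligned}
\mathfrak a&=i^5(-1)^3\prod_{m=1}^3(\omega_mb_m)^3\cdot\frac1{b_1}\Big(-\frac1{b_3}\Big)\Big(\frac1{b_1}+\frac1{b_2}\Big)\Big(\frac1{b_2}-\frac1{b_3}\Big)\Big(\frac1{b_1}+\frac1{b_2}-\frac1{b_3}\Big)\\
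&=-i(\omega_1\omega_2\omega_3)^3(b_1+b_2)(b_2-b_3)\,\mathsf F .
\end{aligned}
\end{equation}
Here $b_m=\varphi(k_m)/\omega_m$. This is an identity between polynomials, so it also holds when some $b_m$ vanishes.

The table also shows that no two of the six forms $r_\pi$ coincide on $\mathcal V$. Hence \emph{$\mathcal V$ is not parallel to any facet of the simplices}. We use this in both remaining steps.

\textbf{Step 3: the region $|z|\ge T^{-5/6}$.} Here $|\mathbf\Phi|\gtrsim|z|\ge T^{-5/6}$. By the divergence theorem, the integral of $e^{ir\cdot\mathbf\Phi}$ over a simplex is at most $CT^{5/6}$ times the sum of the absolute values of the integrals over its facets.

Fix a facet, and use four of the $r_\pi$ as coordinates on it. The range of $d\mathbf\Phi(0)$ is $\mathcal V^\perp$, which does not contain the normal of the facet. So, for small $\kappa$, three of the four coefficients of the restricted phase are local coordinates $z'$ on the space of frequencies.

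Freeze the fourth time variable. The other three range over a convex polytope of diameter $O(T)$, whose normals belong to a fixed finite set. Repeated use of the divergence theorem bounds its Fourier transform by a finite sum of products
\[
C\prod_{i=1}^3\min\big(T,|L_i(z')|^{-1}\big),
\]
where $L_1,L_2,L_3$ are independent linear forms. Since $R\ge T$, the normalized lattice sum of such a product is $O(\log^3T)$. The frozen variable gives a further factor $T$. So this region contributes $O(T^{11/6}\log^3T)$ to \eqref{hex}.

\textbf{Step 4: the region $|z|\lesssim T^{-5/6}$.} Insert a smooth cutoff $\chi_0(T^{5/6}z)$, equal to $1$ for $|z|\le T^{-5/6}$. Each derivative of the summand costs at most $T\le\eps^\delta R$. By Poisson summation, we may therefore replace the sum by an integral with a negligible error.

Next, freeze the amplitude and the Jacobian at $z=0$, and linearize the phase. The integrand changes by $O(T^{-2/3})$ on a set of measure $O(T^5T^{-5/2})$. This is an error $O(T^{11/6})$.

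The integral in $z$ now produces $(2\pi)^3d_j^{-1}$ times an approximate identity of width $T^{5/6}$ in the variable $\lambda=(\lambda_0,\lambda_2,\lambda_3)$. Since $\mathcal V$ is not parallel to any facet, the area of the section of a simplex by $\{\lambda=\text{const}\}$ differs from its value at $\lambda=0$ by $O(T|\lambda|+|\lambda|^2)$. So the approximate identity may be replaced by the Dirac mass, again with an error $O(T^{11/6})$.

If $\mathsf F\ne0$, then two of the $b_m$ are nonzero, so the triad belongs to $\mathcal T$. By \eqref{vol}, \eqref{amp} and \eqref{WG}, the main term of \eqref{hex} is
\[
2s_j\omega_j\,\frac{(2\pi)^3}{d_j}\,\frac{t^2}{2d_2^2}\,W^6(\omega_1\omega_2\omega_3)^3(b_1+b_2)(b_2-b_3)\mathsf F
=t^2\,s_j\omega_j\frac{\Gamma\,\mathsf F}{d_j}\cdot\frac{\Gamma^2}{d_2^2}(b_1+b_2)(b_2-b_3).
\]
Summing over the triads that contain $\xi$ gives \eqref{hexgoal}. This completes the proof of Proposition \ref{propSpec}.\qed

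\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec6}

\subsection{Proof of Theorem \ref{thm1}}
We choose $A'$ in terms of $A$, then $N$ by Lemma \ref{lemGood}, and then $\kappa$.

\textbf{Step 1: existence.} We use the classical local theory for \eqref{WW}; see \cite{AM,ABZ,Lannes}. It says that smooth data give a unique smooth solution, which can be continued as long as $\|u\|_{H^{12}}$ stays bounded.

Work on the event $\mathcal G$, and suppose that \eqref{boot} holds on $[0,T']$. By Propositions \ref{propL2} and \ref{propHigh} and interpolation,
\[
\|w\|_{H^{47/4}}\le\|w\|^{1/48}\|w\|_{H^{12}}^{47/48}\lesssim(T\eps^{A'})^{1/48}R^{C_1+1}.
\]
This is at most $\eps^3$ if $A'$ is large enough. So \eqref{boot} improves, and the solution exists on $[0,T]$. Since $\|u\|_{W^{9,\infty}}\lesssim\|u\|_{W^{10,p}}\lesssim\eta$, this proves (i).

\textbf{Step 2: the mean spectrum.} Let $V^\mu$ be the sum of the series $v^\mu$ up to degree $N$. Proposition \ref{propApp} and \eqref{moll} give
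\[
\|U\|_\cL+\|V^\mu\|_\cL\lessapprox\eps,\qquad \|U-V^\mu\|_\cL\lessapprox\eps(\eps+\mu^{1/2}).
\]
On $\mathcal G$ we have $\|u-U\|\le\eps^2$. By the Cauchy--Schwarz inequality and the comparison of moments, $\E[\mathbf 1_{\mathcal G^c}\|U\|^2]\lessapprox\eps^{3}R$. Hence
\[
\frac1R\sum_\xi\Big|\E[\mathbf 1_{\mathcal G}\mathsf S]-\frac{\E|\widehat{V^\mu}|^2}{\eps^2R}\Big|\lessapprox\eps+\mu^{1/2}.
\]

By parity, \eqref{moll} and \eqref{poinc}, the quantity $\E|\widehat{V^\mu}|^2/(\eps^2R)$ differs from $\sum_{j\le3}\eps^{2j}\mathsf S_j$ by $\lessapprox(\eps^2T)^4=\eps^{4\delta}$. Also $\psi(\tau)=\sum_{j\le3}\tau^j\psi_j+O(\eps^{4\delta})$. All these functions are supported in $S$. By Proposition \ref{propSpec} and the inequality $T\ge\eps^{-1}$, the left side of \eqref{main} is
\[
\lessapprox\eps^{4\delta}+\mu^{1/2}+\mu^{-C_0}\eps+\eps^{1/6}.
\]
Taking $\mu=\eps^{1/(2C_0)}$ proves (ii), with $\nu_0=1/(8C_0)$.

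\textbf{Step 3: individual solutions.} Consider the polynomial
\[
\Xi:=\frac1{\eps^2R^2}\sum_\xi\beta(\xi)|\widehat{V^\mu}(t,\xi)|^2 .
\]
Its mean was computed in Step 2. We have $|d\Xi|\lesssim\eps^{-2}R^{-1}\|V^\mu\|\,\|dV^\mu\|_{\ell^2\to L^2}$. So the Poincar\'e inequality and \eqref{moll} give $\operatorname{Var}\Xi\lessapprox R^{-1}\le\eps^2$.

We apply Chebyshev's inequality with high moments to $\Xi-\E\Xi$, to $\|U-V^\mu\|$ and to $\|V^\mu\|$. On $\mathcal G$, outside an event of probability $\eps^A$, this gives
\[
|\Xi-\E\Xi|+\Big|\frac1R\sum_\xi\beta\,\mathsf S-\Xi\Big|\le\eps^{\nu_0}.
\]
This proves (iii).\qed

\subsection{Proof of Theorem \ref{thm2}}
Consider the triad in the hypothesis. Since $\mathsf F\ne0$, we have $b_1+b_2>0$. Its lowest frequency $k_1=y_\ell(q)$ belongs to no other triad, so $\mathcal D[\varphi](k_1)\ne0$. The function $\mathcal D[\varphi]$ is continuous. We can therefore choose $\beta\in C_c^\infty(\R)$ with $|\beta|\le1$ and $c_*:=\int\beta\,\mathcal D[\varphi]\,d\xi>0$.

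Apply Theorem \ref{thm1}(iii) at $t=T$. The Riemann sum of $\beta\mathcal D[\varphi]$ tends to $c_*$, and the error is $o(\eps^{3\delta})$ because $3\delta<\nu_0$. This proves the first assertion. For the second, take $\delta$ so small that also $3\delta<\nu$, and note that $\eps^\delta\le\tau_0$ for small $\eps$.\qed

\end{document}
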